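\documentclass[11pt]{amsart}
\usepackage{amssymb,esint}

\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\M}{M^{+}(\R^n)}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{Definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Uniqueness for equations with measure data]{Uniqueness for Quasilinear Elliptic Equations\\ with Sublinear Terms and General Measure Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all positive $p$-superharmonic solutions of
$$-\Delta_p u=\sigma\,u^q+\mu\quad\text{on }\R^n,$$
where $0<q<p-1$ and $\sigma,\mu\ge0$ are arbitrary locally finite measures. If a solution exists, then there is exactly one for each value of $\liminf_{x\to\infty}u\ge 0$. In particular, the minimal solution of Cao and Verbitsky is the only solution of their problem.

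The proof rests on a comparison principle which allows measures that charge sets of zero $p$-capacity. The same method gives uniqueness of renormalized solutions in bounded open sets for all finite signed measures, when $1<p<n$. The results hold for homogeneous operators $\dv\A(x,\nabla u)$ that are uniformly strictly monotone. An example shows that they fail under strict monotonicity alone.
\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the problem
\begin{equation}\label{eq1}
\left\{\begin{array}{ll}
-\Delta_pu=\sigma\,u^q+\mu &\text{in }\R^n,\\[4pt]
\displaystyle\liminf_{x\to\infty}u(x)=c, & u>0.
\end{array}\right.
\end{equation}
Here $1<p<n$, $0<q<p-1$, $c\ge0$, and $\sigma,\mu$ belong to the class $\M$ of nonnegative locally finite Borel measures. Solutions are $p$-superharmonic, or equivalently locally renormalized. The range $p\ge n$ is of no interest, since nonnegative $p$-superharmonic functions on $\R^n$ are then constant. Our aim is to show that \eqref{eq1} has at most one solution, with no further assumption on the measures or on the solution.

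Existence and size of solutions are described by two potentials,
$$
\W\sigma(x)=\int_0^\infty\left[\frac{\sigma(B(x,r))}{r^{n-p}}\right]^{\frac1{p-1}}\frac{dr}r,\qquad
\K\sigma(x)=\int_0^\infty\left[\frac{\kappa(B(x,r))^{\frac{q(p-1)}{p-1-q}}}{r^{n-p}}\right]^{\frac1{p-1}}\frac{dr}r .
$$
The first is the Wolff potential. The second is the intrinsic potential of Cao and Verbitsky \cite{CV}, in which $\kappa(B)$ is the least constant such that $\|\W\nu\|_{L^q(B,d\sigma)}\le\kappa(B)\,\nu(\R^n)^{1/(p-1)}$ for all $\nu\in\M$. Put
$$
\theta=\frac q{p-1},\qquad \Psi=\K\sigma+(\W\sigma)^{\frac1{1-\theta}},\qquad \Phi_c=\Psi+\W\mu+c^\theta\,\W\sigma .
$$
With $B_r=B(0,r)$, the existence criterion reads
\begin{equation}\label{crit}
\int_1^\infty\left[\frac{\sigma(B_r)+\kappa(B_r)^{\frac{q(p-1)}{p-1-q}}+\mu(B_r)}{r^{n-p}}\right]^{\frac1{p-1}}\frac{dr}r<\infty .
\end{equation}

For $\mu=0$ and $c=0$, the main theorem of \cite{CV} states that \eqref{crit} is necessary and sufficient for solvability, and that there is a minimal solution, which is comparable to $\Psi$. Verbitsky \cite{V1} allowed $\mu\ne0$ and showed that every solution with $c=0$ is comparable to $\Phi_0$. For $p=2$, uniqueness was proved by Brezis and Kamin \cite{BK} for bounded solutions, and by Verbitsky \cite{V2} in general.

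For $p\neq2$, the strongest result known to us is that of Phuc and Verbitsky \cite{PV}. It gives uniqueness for $c=0$ under two restrictions. First, $\mu$ must be \emph{diffuse}, that is, it must vanish on sets of zero $p$-capacity. Second, the solutions must be \emph{reachable} by approximation with compactly supported data; this holds, for instance, if $\lim_{x\to\infty}u=0$.

Each restriction reflects an open question about the equation $-\Delta_pu=\mu$. The first is the uniqueness of renormalized solutions with general measure data, left open by Dal Maso, Murat, Orsina and Prignet \cite{DMOP}. It is known for diffuse data \cite{BGO}, for a Dirac mass \cite{KV} (see also the recent preprint \cite{Car} on Carnot groups), and under extra conditions on the difference of two solutions \cite{DMOP,G}. The second is raised in \cite[Sec.~3]{PV}: even for diffuse $\mu$, must every solution on $\R^n$ with $\liminf_{x\to\infty}u=0$ be the minimal one? We answer both questions affirmatively.

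\medskip

We work with the operators of Heinonen, Kilpel\"ainen and Martio \cite{HKM}. Thus $\A:\R^n\times\R^n\to\R^n$ is a Carath\'eodory function such that, for a.e.\ $x$, all $\xi\ne\eta$ and all real $t\ne0$,
\begin{equation}\label{struct}
\begin{gathered}
\A(x,\xi)\cdot\xi\ge\alpha|\xi|^p,\qquad|\A(x,\xi)|\le\beta|\xi|^{p-1},\\
(\A(x,\xi)-\A(x,\eta))\cdot(\xi-\eta)>0,\qquad \A(x,t\xi)=|t|^{p-2}t\,\A(x,\xi),
\end{gathered}
\end{equation}
where $\alpha,\beta>0$. We call $\A$ \emph{uniformly strictly monotone} if for each $\ep>0$ there is $C_\ep$ such that, for a.e.\ $x$ and all $\xi,\eta$,
\begin{equation}\label{U}
|\xi-\eta|^p\le\ep\,(|\xi|^p+|\eta|^p)+C_\ep\,(\A(x,\xi)-\A(x,\eta))\cdot(\xi-\eta).
\end{equation}
By compactness, \eqref{U} follows from \eqref{struct} whenever $\A$ does not depend on $x$. In particular, it holds for $\Delta_p$.

Let $\omega[u]=-\dv\A(x,\nabla u)$ denote the Riesz measure of an $\A$-superharmonic function $u$. If $u\ge0$ is $\A$-superharmonic on $\R^n$ and $u\in L^q_\loc(d\sigma)$, we call $u$ a solution, subsolution or supersolution of
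\begin{equation}\label{eqA}
-\dv\A(x,\nabla u)=\sigma\,u^q+\mu\quad\text{in }\R^n
\end{equation}
according as $\omega[u]$ is $=$, $\le$ or $\ge u^q\sigma+\mu$. By the minimum principle, $\liminf_{x\to\infty}u=\inf u$.

\begin{theorem}\label{main}
Let $1<p<n$, $0<q<p-1$, and let $\sigma,\mu\in\M$ be not both zero. Assume \eqref{struct}, and assume either that \eqref{U} holds or that $\mu$ is diffuse.

{\rm(i)} If \eqref{crit} holds, then for each $c\ge0$ equation \eqref{eqA} has exactly one positive solution $u_c$ with $\liminf_{x\to\infty}u_c=c$. It satisfies
$$C^{-1}\Phi_c\le u_c-c\le C\,\Phi_c\quad\text{on }\R^n,\qquad C=C(n,p,q,\alpha,\beta).$$

{\rm(ii)} If \eqref{eqA} has a positive supersolution $v$, then \eqref{crit} holds. Moreover, every subsolution $u$ with $\inf u\le\inf v$ satisfies $u-\inf u\le v-\inf v$.
\end{theorem}

The criterion and the estimates are essentially those of \cite{CV,V1}. The new assertions are uniqueness and comparison. For the $p$-Laplacian with $p\ne2$, they are new even when $\mu=0$ and $c=0$. They follow from the next theorem.

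\begin{theorem}\label{comp}
Let $1<p<n$ and assume \eqref{struct}. Let $u,v\ge0$ be $\A$-superharmonic on $\R^n$, with
$$\omega[u]\le\omega[v],\qquad\liminf_{x\to\infty}u(x)=0 .$$
If \eqref{U} holds, or if $\omega[u]$ is diffuse, then $u\le v$ on $\R^n$.
\end{theorem}

In bounded open sets we can also allow measures that change sign.

\begin{theorem}\label{bdd}
Let $1<p<n$ and assume \eqref{struct} and \eqref{U}. Let $\Omega\subset\R^n$ be bounded and open, and let $\mu_1\le\mu_2$ be finite signed measures on $\Omega$. If $u_i$ is a renormalized solution of
$$-\dv\A(x,\nabla u_i)=\mu_i\ \text{ in }\Omega,\qquad u_i=0\ \text{ on }\partial\Omega\qquad(i=1,2),$$
then $u_1\le u_2$ a.e. In particular, renormalized solutions are unique.
\end{theorem}

Condition \eqref{U} cannot be omitted from any of these theorems.

\begin{theorem}\label{ex}
For every $1<p<n$ there is an $\A$ satisfying \eqref{struct} for which $-\dv\A(x,\nabla u)=\delta_0$ has infinitely many positive $\A$-superharmonic solutions on $\R^n$ with $\inf u=0$, and infinitely many renormalized solutions in the unit ball with zero boundary values.
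\end{theorem}

Bj\"orn, Bj\"orn, Eriksson-Bique and Zhou \cite{BBEZ} found nonunique Green functions for an energy given by a norm that is not strictly convex. Our example perturbs a degenerate norm of this kind into a strictly monotone operator.

The main step is Theorem~\ref{fatou}, a nonlinear counterpart of the Fatou--Na\"im--Doob theorem \cite{Do}. It identifies the behavior of a quotient $u/w$ near the set $\{w=\infty\}$. Its proof starts from a Picone identity of the kind used in \cite{BO,DS}, and then differentiates that identity along a suitable sequence of balls. The behavior at infinity is handled separately, by De Giorgi's iteration. Homogeneity of $\A$ is essential in both steps. We do not treat non-homogeneous or $k$-Hessian operators.

Sec.~\ref{pre} collects known results. Sec.~\ref{est} contains two estimates for superharmonic functions, which are used in Sec.~\ref{sing} to prove Theorem~\ref{fatou}. Theorems \ref{main}--\ref{bdd} are proved in Sec.~\ref{proofs}, and Theorem~\ref{ex} in Sec.~\ref{example}.

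\section{Preliminaries}\label{pre}

From now on $1<p<n$ and \eqref{struct} holds. We write $\A(\xi)$ for $\A(x,\xi)$ and ``superharmonic'' for ``$\A$-superharmonic''. A function is \emph{entire} if it is defined on $\R^n$. We put
$$T_k(s)=\max(-k,\min(s,k)),\qquad J(s)=|s|^{p-2}s,\qquad p'=\tfrac p{p-1},$$
and $\nabla u=\lim_k\nabla T_k(u)$. Sobolev functions are taken quasicontinuous. A signed Radon measure splits uniquely as $\mu=\mu_0+\mu_s$, where $\mu_0$ is diffuse and $\mu_s$ is carried by a set of zero $p$-capacity.

The following facts are in \cite[Chapters 3, 7 and 10]{HKM}. A superharmonic function equals its essential lower limit at each point, so an a.e.\ inequality between two such functions holds everywhere. It is finite outside a set of zero $p$-capacity. If $w\ge0$ is superharmonic in $2B$, then the weak Harnack inequality holds:
\begin{equation}\label{WH}
\left(\fint_Bw^s\,dx\right)^{1/s}\le C_s\inf_Bw,\qquad 0<s<\frac{n(p-1)}{n-p}.
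\end{equation}
An increasing limit of superharmonic functions is superharmonic if it is finite a.e. The Riesz measures then converge weakly \cite{TW}.

\begin{theorem}[\cite{KM}; see {\cite[Sec.~3]{PV}}]\label{wolff}
There is $K=K(n,p,\alpha,\beta)\ge1$ such that every entire superharmonic $u\ge0$ satisfies
$$K^{-1}\,\W(\omega[u])\le u-\inf u\le K\,\W(\omega[u]).$$
If $\nu\in\M$ and $\W\nu\not\equiv\infty$, then there is such a $u$ with $\omega[u]=\nu$ and $\inf u=0$.
\end{theorem}

\begin{lemma}[{\cite[Lemma 3.1, Corollary 3.2]{CV}}]\label{avg}
Let $s=\min(1,p-1)$ and $\nu\in\M$. Then
$$\left(\fint_{B(x,r)}(\W\nu)^s\,dy\right)^{1/s}\le C\int_r^\infty\left[\frac{\nu(B(x,t))}{t^{n-p}}\right]^{\frac1{p-1}}\frac{dt}t .$$
If $\W\nu\not\equiv\infty$, then the right-hand side is finite for all $x$ and $r>0$, $\W\nu<\infty$ a.e., and $\inf\W\nu=0$.
\end{lemma}

Parts (a) and (b) of the next theorem are \cite[Theorem 4.8, Lemma 3.6]{CV}. Part (c) is \cite[Lemma 3.3]{V1}.

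\begin{theorem}\label{int}
Let $\sigma\ne0$.

{\rm(a)} If $0<v\in L^q_\loc(d\sigma)$ and $v\ge\W(v^q\sigma)$ on $\R^n$, then $v\ge C^{-1}\Psi$ on $\R^n$, and $\sigma$ is diffuse.

{\rm(b)} If \eqref{crit} holds, then there is $0<z\in L^q_\loc(d\sigma)$ with $z=\W(z^q\sigma)$, $\inf z=0$ and $C^{-1}\Psi\le z\le C\Psi$.

{\rm(c)} For all $\nu\in\M$ we have $\W((\W\nu)^q\sigma)\le C(\W\nu)^\theta\,\Psi^{1-\theta}$.
\end{theorem}

The properties of solutions that we need are collected in a definition.

\begin{Definition}
A function $u$, finite a.e., is a \emph{local solution} in an open set $\Omega$ with datum $\mu$ if $T_k(u)\in W^{1,p}_\loc(\Omega)$ for all $k$, $|\nabla u|^{p-1}\in L^1_\loc(\Omega)$, $-\dv\A(\nabla u)=\mu$ in distributions, and the following hold. For each compact $F\subset\Omega$,
\begin{equation}\label{en}
\int_{F\cap\{|u|<k\}}|\nabla u|^p\,dx\le C_F\,k,\qquad k\ge1 .
\end{equation}
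For each compactly supported $\phi\in W^{1,p}(\Omega)\cap L^\infty(\Omega)$ that vanishes a.e.\ on $\{|u|>k\}$ for some $k$,
\begin{equation}\label{test}
\int\A(\nabla u)\cdot\nabla\phi\,dx=\int\phi\,d\mu_0 .
\end{equation}
\end{Definition}

A superharmonic $u\ge0$ is a local solution with datum $\omega[u]$, and $\omega[u]_s$ is carried by $\{u=\infty\}$ \cite[Theorem 3.15, Lemma 2.9]{KKT}.

Let $\Omega$ be bounded and $\mu$ finite. One of the equivalent definitions in \cite[Sec.~2]{DMOP} is as follows. A function $u$, finite a.e., is a \emph{renormalized solution} with zero boundary values if $T_k(u)\in W^{1,p}_0(\Omega)$ for all $k$, $|\nabla u|^{p-1}\in L^s(\Omega)$ for $s<n/(n-1)$, and
\begin{equation}\label{ren}
\int_\Omega\A(\nabla T_k(u))\cdot\nabla\phi\,dx=\int_{\{|u|<k\}}\phi\,d\mu_0+\int_\Omega\phi\,d(\lambda_k^+-\lambda_k^-)
\end{equation}
for all $\phi\in W^{1,p}_0(\Omega)\cap L^\infty(\Omega)$. Here $\lambda_k^\pm\ge0$ are finite diffuse measures, carried by $\{u=\pm k\}$, which converge narrowly to $\mu_s^\pm$. Such a $u$ is a local solution. Moreover, \eqref{en} holds with $F=\Omega$, and in \eqref{test} one may replace compact support by $\phi\in W_0^{1,p}(\Omega)$.

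\medskip

We shall cut off at high levels of a reference function. Let $w$ be entire and superharmonic with $\inf w=1$, and let $\omega=\omega[w]$. For $N\ge1$ put
\begin{gather*}
E_N=\{N<w<2N\},\qquad\eta_N=\min\big(1,(2-w/N)_+\big),\\
de_N=N^{-1}\chi_{E_N}\,\A(\nabla w)\cdot\nabla w\,dx .
\end{gather*}
Then $\nabla\eta_N=-N^{-1}\chi_{E_N}\nabla w$, and $\eta_N\uparrow1$ quasieverywhere.

Let $u$ be a local solution in $\Omega$ with datum $\mu$ and $|u|\le Lw$. Set $H=|\nabla u|+|\nabla w|$. By \eqref{en},
\begin{equation}\label{H}
\frac1N\int_{F\cap\{w<2N\}}H^p\,dx\le C_F .
\end{equation}
Hence $H^pw^{-1-\ep}\in L^1_\loc(\Omega)$ for every $\ep>0$.

If $f$ is a locally Lipschitz function of $(u,w)$ and $\vp\in C_0^\infty(\Omega)$, then $\vp\,\eta_Nf$ is admissible in \eqref{test} for both $u$ and $w$. Suppose in addition that $f$, $f|\nabla w|/w$ and the formal gradient of $f$ lie in $L^p_\loc$. Letting $N\to\infty$ in $\eta_Nf$ then shows that $f\in W^{1,p}_\loc$.

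Finally, take $\phi=\vp\,\eta_N$ in \eqref{test} and compare with the distributional equation. This gives
\begin{equation}\label{flux}
\lim_{N\to\infty}\frac1N\int_{E_N}\vp\,\A(\nabla u)\cdot\nabla w\,dx=\int\vp\,d\mu_s .
\end{equation}
In particular, $e_N\to\omega_s$ weakly.

\section{Estimates for superharmonic functions}\label{est}

We fix the exponents
$$\gamma=\frac{p-1}{2np},\qquad a=(p-1)(1+\gamma)=(p-1-\gamma)+p\gamma .$$
Since $\gamma<(p-1)/(n-p+1)$, we have
\begin{equation}\label{expo}
a\le\frac{n(p-1-\gamma)}{n-p}<\frac{n(p-1)}{n-p}.
\end{equation}
In this section $w$ is entire and superharmonic, $\inf w=1$, and $\omega=\omega[w]$. Constants depend only on $n,p,\alpha,\beta$ unless indicated. We begin with a two-weight Poincar\'e inequality.

\begin{lemma}\label{poin}
Let $B$ be a ball of radius $r$, let $l=\inf_Bw$, and let $f\in W^{1,1}(B)$ have mean value $f_B$. Then
$$\int_B|f-f_B|^p\,w^a\,dx\le C\,r^p\,l^{p\gamma}\int_B|\nabla f|^p\,w^{p-1-\gamma}\,dx .$$
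\end{lemma}

\begin{proof}
The Riesz potential bound for $f-f_B$ and H\"older's inequality give
$$|f(x)-f_B|^p\le Cr^{p-1}\int_B|\nabla f(y)|^p\,|x-y|^{1-n}\,dy .$$
So it suffices to show that, for $y\in B$,
\begin{equation}\label{I1}
\int_Bw(x)^a\,|x-y|^{1-n}\,dx\le C\,r\,l^{p\gamma}\,w(y)^{p-1-\gamma}.
\end{equation}
Let $m_i$ be the infimum of $w$ on $B(y,2^{1-i}r)$, $i\ge0$. By \eqref{WH}, the left-hand side of \eqref{I1} is at most $Cr\sum_i2^{-i}m_i^a$. Now $m_i\le w(y)$. By \eqref{WH} again,
$$m_i^{p-1}\le C2^{in}\fint_{3B}w^{p-1}\,dx\le C2^{in}l^{p-1}.$$
Since $np\gamma/(p-1)=1/2$, it follows that $m_i^a\le C2^{i/2}\,l^{p\gamma}\,w(y)^{p-1-\gamma}$. Summing over $i$ gives \eqref{I1}.
\end{proof}

The next lemma finds balls on which the gradient of $w$ is controlled by the mass of $\omega$ alone.

\begin{lemma}\label{good}
Suppose $w(x)=\infty$. Then there are balls $B$ centered at $x$, of arbitrarily small radius, such that
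\begin{equation}\label{goodball}
0<\omega(B)\le C\,\omega(\tfrac18B),\qquad\int_B|\nabla w|^p\,w^{-1-\gamma}\,dy\le C\,\omega(B)\,\big(\inf_Bw\big)^{-\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
Let $z>0$ be superharmonic and let $\zeta\ge0$ be a Lipschitz cut-off function. Testing the supersolution $T_k(z)$ with $\zeta\,T_k(z)^{-\gamma}$ and letting $k\to\infty$ gives
\begin{equation}\label{cac}
\int\zeta\,|\nabla z|^pz^{-1-\gamma}\,dy\le C\int|\nabla\zeta|\,|\nabla z|^{p-1}z^{-\gamma}\,dy .
\end{equation}
Replacing $\zeta$ by $\zeta^p$ and using H\"older's inequality, we get
\begin{equation}\label{cac2}
\int\zeta^p|\nabla z|^pz^{-1-\gamma}\,dy\le C\int|\nabla\zeta|^pz^{p-1-\gamma}\,dy .
\end{equation}

Let $B=B(x,r)$ and $d=\inf_Bw-\inf_{8B}w$. The function $z=w-\inf_{8B}w+\ep$ is positive in $8B$, and $\inf_{4B}z\le d+\ep$. By \eqref{cac2} and \eqref{WH},
\begin{align*}
\int_{2B}|\nabla w|^{p-1}dy&\le\left(\int_{2B}|\nabla z|^pz^{-1-\gamma}dy\right)^{1/p'}\left(\int_{2B}z^a\,dy\right)^{1/p}\\
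&\le C\,r^{n-p+1}(d+\ep)^{p-1}.
\end{align*}
Let $\ep\to0$. Take a cut-off function supported in $2B$ and equal to $1$ on $B$. Use it in the equation for $w$, and in \eqref{cac} with $z=w$. Since $\inf_Bw\le C\inf_{2B}w$ by \eqref{WH}, we obtain
\begin{equation}\label{dbound}
\omega(B)+\big(\inf_Bw\big)^\gamma\int_B|\nabla w|^pw^{-1-\gamma}\,dy\le C\,r^{n-p}d^{p-1}.
\end{equation}

Now let $B_j=B(x,8^{-j})$, $l_j=\inf_{B_j}w$ and $t_j=[8^{j(n-p)}\omega(B_j)]^{1/(p-1)}$. Theorem~\ref{wolff} and Lemma~\ref{avg} give
\begin{equation}\label{lj}
l_j\le C_1+C_0\sum_{i=0}^jt_i,
\end{equation}
where $C_0=C_0(n,p,\alpha,\beta)$ and $C_1<\infty$ is independent of $j$. By lower semicontinuity $l_j\to\infty$. Hence $\sum t_i=\infty$, and $\omega(B_j)>0$ for all $j$.

If $l_j-l_{j-1}>2C_0t_{j+1}$ held for all large $j$, summation would contradict \eqref{lj}. So the reverse inequality holds for infinitely many $j$. For these $j$ and $B=B_j$, the right-hand side of \eqref{dbound} is at most $C\omega(B_{j+1})$. This proves \eqref{goodball}.
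\end{proof}

\section{Solutions near the singular set}\label{sing}

In this section $w$, $\omega$, $E_N$, $\eta_N$ and $e_N$ are as in Sec.~\ref{pre}, and \eqref{U} is assumed.

\begin{theorem}\label{fatou}
Let $u$ be a local solution in $\Omega$ with $|u|\le Lw$. Suppose its datum is $\mu=\rho\,\omega$, where $|\rho|\le1$. Then, for all $g\in C(\Omega)$ and $\vp\in C_c(\Omega)$,
\begin{equation}\label{fat}
\lim_{N\to\infty}\frac1N\int_{E_N}\vp\,\big|(\A(\nabla u)-g\,\A(\nabla w))\cdot\nabla w\big|\,dx=\int\vp\,|\rho-g|\,d\omega_s .
\end{equation}
\end{theorem}

\begin{proof}
Constants may now depend on $L$. Put $\tau=u/w$ and $H=|\nabla u|+|\nabla w|$. By \eqref{H}, $\tau\in W^{1,p}_\loc(\Omega)$, and $w\nabla\tau=\nabla u-\tau\nabla w$. Define
\begin{align*}
D&=\big(\A(\nabla u)-\A(\tau\nabla w)\big)\cdot(\nabla u-\tau\nabla w)\ge0,\\
Y&=\tfrac1p|\tau|^p\A(\nabla w)-\tau\,\A(\nabla u).
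\end{align*}
Then $|Y|\le CH^{p-1}$. By \eqref{struct} and Young's inequality, and by \eqref{U},
\begin{equation}\label{HD}
H^p\le C(D+|\nabla w|^p),\qquad |w\nabla\tau|^p\le\ep H^p+C_\ep D\quad(\ep>0).
\end{equation}

\emph{Step 1: a Picone identity.} Let $\vp\in C_0^\infty(\Omega)$. Apply \eqref{test} to $w$ with $\phi=\frac1p|\tau|^p\vp\,\eta_N$, and to $u$ with $\phi=\tau\vp\,\eta_N$. Subtracting, and using $J(\tau)\A(\nabla w)=\A(\tau\nabla w)$, we find
\begin{equation}\label{pic}
\begin{aligned}
\int\eta_NY\cdot\nabla\vp\,dx={}&\int\vp\,\eta_N\frac Dw\,dx+\int\vp\,\eta_N\Big(\frac{|\tau|^p}p-\rho\tau\Big)d\omega_0\\
&+\frac1N\int_{E_N}\vp\,Y\cdot\nabla w\,dx .
\end{aligned}
\end{equation}
The last term is bounded in $N$ by \eqref{H}. The left-hand side and the integral against $\omega_0$ are bounded as well. Therefore
$$D/w\in L^1_\loc(\Omega).$$
In particular, $N^{-1}\int_{F\cap E_N}D\,dx\to0$ for every compact $F\subset\Omega$. By \eqref{HD} and \eqref{H}, $N^{-1}\int_{F\cap E_N}|w\nabla\tau|^pdx\to0$.

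For $0<\delta\le1$, apply monotonicity to the vectors $\nabla u$ and $(\tau\pm\delta)\nabla w$. This gives
$$\pm\,\delta\,\big(\A(\nabla u)-J(\tau\pm\delta)\A(\nabla w)\big)\cdot\nabla w\le CH^{p-1}|w\nabla\tau| .$$
Integrate over $F\cap E_N$ and divide by $N$. Let $N\to\infty$ and then $\delta\to0$. Since $J$ is uniformly continuous on bounded sets, we obtain
\begin{equation}\label{align}
\lim_{N\to\infty}\frac1N\int_{F\cap E_N}\big|(\A(\nabla u)-J(\tau)\A(\nabla w))\cdot\nabla w\big|\,dx=0 .
\end{equation}

\emph{Step 2: the limiting distribution of $\tau$.} It suffices to prove \eqref{fat} along a subsequence of any given sequence $N\to\infty$. We may therefore assume that the images of $e_N$ under $x\mapsto(x,\tau(x))$ converge weakly on $\Omega\times[-L,L]$. The limit projects to $\omega_s$. By disintegration, there are probability measures $\pi_x$ on $[-L,L]$ such that
\begin{equation}\label{young}
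\int f(x,\tau(x))\,de_N\to\iint f(x,s)\,d\pi_x(s)\,d\omega_s(x)
\end{equation}
for all $f\in C_c(\Omega\times[-L,L])$. Put $m(x)=\int|s|^p\,d\pi_x(s)$. By \eqref{flux}, \eqref{align} and \eqref{young},
\begin{equation}\label{mom}
\int J(s)\,d\pi_x(s)=\rho(x)\qquad\omega_s\text{-a.e.}
\end{equation}
In the same way, the last term of \eqref{pic} tends to $-\frac1{p'}\int\vp\,m\,d\omega_s$. Consequently $-\dv Y$ is a signed Radon measure, namely
$$\nu:=-\dv Y=\frac Dw\,dx+\Big(\frac{|\tau|^p}p-\rho\tau\Big)\omega_0-\frac m{p'}\,\omega_s .$$

We claim that
\begin{equation}\label{claim}
m\le|\rho|^{p'}\qquad\omega_s\text{-a.e.}
\end{equation}
Since $|s|^p=|J(s)|^{p'}$, \eqref{mom} and \eqref{claim} force equality in Jensen's inequality. So $J(s)=\rho(x)$ for $\pi_x$-a.e.\ $s$. Then \eqref{fat} follows from \eqref{align} and \eqref{young} with $f=\vp\,|J(s)-g|$.

\emph{Step 3: proof of \eqref{claim}.} The set $\{w=\infty\}$ carries $\omega_s$, and it is null for $\omega_0$ and for Lebesgue measure. By the Besicovitch differentiation theorem, $\omega_s$-almost every $x\in\Omega$ has the following properties: $w(x)=\infty$ and, for $B=B(x,r)$ with $r\to0$,
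\begin{equation}\label{dens}
\frac1{\omega(B)}\int_B\frac Dw\,dy\to0,\qquad\frac{\nu(B)}{\omega(B)}\to-\frac{m(x)}{p'},\qquad\frac{\mu(B)}{\omega(B)}\to\rho(x).
\end{equation}
Fix such an $x$, and let $B$ run through the balls of Lemma~\ref{good}. Write $l=\inf_Bw$, and let $\tau_B$ be the mean value of $\tau$ on $B$.

By \eqref{dens}, $\int_BD\,w^{-1-\gamma}dy=o(1)\,\omega(B)\,l^{-\gamma}$. Together with \eqref{HD} and \eqref{goodball}, this gives
$$\int_BH^pw^{-1-\gamma}dy\le C\,\omega(B)\,l^{-\gamma},\qquad\int_B|\nabla\tau|^pw^{p-1-\gamma}dy=o(1)\,\omega(B)\,l^{-\gamma}.$$
By H\"older's inequality and Lemma~\ref{poin},
\begin{equation}\label{err}
\begin{aligned}
\int_B|\tau-\tau_B|\,H^{p-1}dy&\le\left(\int_BH^pw^{-1-\gamma}dy\right)^{1/p'}\left(\int_B|\tau-\tau_B|^pw^a\,dy\right)^{1/p}\\
&=o(1)\,r\,\omega(B).
\end{aligned}
\end{equation}
Note that the powers of $l$ cancel.

Let $\vp_B(y)=\min\big(1,2(1-|y-x|/r)_+\big)$. Then $|\nabla\vp_B|\le2/r$, and $\int\vp_B\,d\omega\ge C^{-1}\omega(B)$ by \eqref{goodball}. Replacing $\tau$ by the constant $\tau_B$ changes $Y$ by at most $C|\tau-\tau_B|H^{p-1}$. Hence \eqref{err} and the distributional equations for $w$ and $u$ yield
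$$\int\vp_B\,d\nu=\int Y\cdot\nabla\vp_B\,dy=\frac{|\tau_B|^p}p\int\vp_B\,d\omega-\tau_B\int\vp_B\,d\mu+o(1)\,\omega(B).$$
Divide by $\int\vp_B\,d\omega$. Since $\vp_B$ is an average of indicator functions of balls centered at $x$, \eqref{dens} gives
$$-\frac{m(x)}{p'}=\frac{|\tau_B|^p}p-\tau_B\,\rho(x)+o(1)\ge-\frac{|\rho(x)|^{p'}}{p'}+o(1).$$
The last step is Young's inequality. This proves \eqref{claim}.
\end{proof}

\begin{cor}\label{kato}
Let $u_1,u_2$ be local solutions in $\Omega$ with data $\mu_1\le\mu_2$. Suppose that $|u_i|\le Lw$ and $|\mu_i|\le\omega$. Then, for every compact $F\subset\Omega$,
\begin{equation}\label{K}
\lim_{N\to\infty}\frac1N\int_{F\cap E_N}\big[(\A(\nabla u_1)-\A(\nabla u_2))\cdot\nabla w\big]_+\,dx=0 .
\end{equation}
\end{cor}

\begin{proof}
Write $\mu_i=\rho_i\,\omega$ with $\rho_1\le\rho_2$, and choose $\vp\in C_c(\Omega)$ with $\vp\ge\chi_F$. By Theorem~\ref{fatou}, for any continuous $g_1,g_2$ the upper limit in \eqref{K} is at most
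$$\int\vp\,\big(|\rho_1-g_1|+|\rho_2-g_2|+(g_1-g_2)_+\big)\,d\omega_s .$$
Now let $g_i\to\rho_i$ in $L^1(\vp\,d\omega_s)$.
\end{proof}

\section{Proofs of Theorem~\ref{main}, Theorem~\ref{comp}, and Theorem~\ref{bdd}}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{comp}]
We may assume $\inf v=0$. Take $w=1+v$ as the reference function, and put $H=|\nabla u|+|\nabla v|$. By Theorem~\ref{wolff}, $u\le K^2v$.

We first check that \eqref{K} holds with $u_1=u$ and $u_2=v$. Under \eqref{U}, this is Corollary~\ref{kato}. Suppose instead that $\omega[u]$ is diffuse. Apply \eqref{flux} with reference function $1+u$ and sum over dyadic levels. This gives $\int_{F\cap\{u<k\}}|\nabla u|^pdx=o(k)$. The integrand in \eqref{K} is at most $\beta|\nabla u|^{p-1}|\nabla v|$, so \eqref{K} follows from H\"older's inequality and \eqref{H}. No further use is made of \eqref{U}.

\emph{Step 1: a Caccioppoli inequality.} For $s\ge0$ let
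$$G_1(s)=s+1-(1+s)^{1-\gamma},\qquad G_2(s)=s+(1+s)^{1-\gamma},\qquad b_i=(G_i')^{p-1}.$$
Then $\gamma\le G_1'\le1\le G_2'\le2$. Both $b_1'$ and $-b_2'$ are at least $C^{-1}(1+s)^{-1-\gamma}$. Put $U=G_1(u)$ and $V=G_2(v)$, so that $\gamma u\le U\le u$ and $V\ge1+v$. For $1\le\lambda\le2$ let
$$S_\lambda=\{U>\lambda V\}\subset\{u>1+v\}.$$
We claim that, for $0\le\zeta\in C_0^\infty(\R^n)$,
\begin{equation}\label{dg}
\int_{S_\lambda}\zeta^pH^pu^{-1-\gamma}\,dx\le C\int_{S_\lambda}|\nabla\zeta|^p\,u^a\,dx .
\end{equation}

Let $\Theta=\min(1,j(U-\lambda V)_+)$ with $j\ge1$, and let $\phi=\zeta^p\eta_N\Theta$. Apply \eqref{test} to $u$ with the test function $b_1(u)\phi$, and to $v$ with $\lambda^{p-1}b_2(v)\phi$. Since $b_1\le1\le b_2$ and $\omega[u]_0\le\omega[v]_0$, subtraction gives
$$\int\phi\,\big[b_1'(u)\A(\nabla u)\cdot\nabla u-\lambda^{p-1}b_2'(v)\A(\nabla v)\cdot\nabla v\big]dx+\int X\cdot\nabla\phi\,dx\le0,$$
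where
$$X=b_1(u)\A(\nabla u)-\lambda^{p-1}b_2(v)\A(\nabla v)=\A(\nabla U)-\A(\lambda\nabla V).$$
On $S_\lambda$ the expression in square brackets is at least $C^{-1}H^pu^{-1-\gamma}$. By monotonicity, $X\cdot\nabla\Theta\ge0$. Also $X\cdot\nabla v\le[(\A(\nabla u)-\A(\nabla v))\cdot\nabla v]_+$. Hence
\begin{align*}
C^{-1}\int\phi\,H^pu^{-1-\gamma}dx\le{}&\int_{S_\lambda}\zeta^{p-1}|\nabla\zeta|\,H^{p-1}dx\\
&+\frac1N\int_{E_N}\zeta^p\big[(\A(\nabla u)-\A(\nabla v))\cdot\nabla v\big]_+dx .
\end{align*}
Let $N\to\infty$ using \eqref{K}, and then let $j\to\infty$. The left-hand side of \eqref{dg} is thus finite, and Young's inequality gives \eqref{dg}.

\emph{Step 2: iteration.} Fix $1<\Lambda<2$ and $R>0$. For $k\ge0$ put
$$\lambda_k=\Lambda-(\Lambda-1)2^{-k},\qquad Q_k=B(0,(1+2^{-k})R),\qquad y_k=R^{-n}\int_{Q_k\cap S_{\lambda_k}}u^a\,dx .$$
Let $f=1/\lambda_k-V/U$ on $S_{\lambda_k}$, and $f=0$ elsewhere. Then $0\le f\le1$ and $|\nabla f|\le CH/u$ on $S_{\lambda_k}$. Moreover, $f\ge(\Lambda-1)2^{-k-3}$ on $S_{\lambda_{k+1}}$.

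Choose $\zeta\in C_0^\infty(Q_k)$ with $0\le\zeta\le1$, $\zeta=1$ on $Q_{k+1}$ and $|\nabla\zeta|\le C2^k/R$. By the remarks after \eqref{H}, the function $h=\zeta f\,u^{(p-1-\gamma)/p}$ belongs to $W^{1,p}(\R^n)$. Since $u>1$ on $S_{\lambda_k}$, \eqref{dg} gives
$$\int|\nabla h|^pdx\le C\int_{S_{\lambda_k}}\big(\zeta^pH^pu^{-1-\gamma}+|\nabla\zeta|^pu^a\big)dx\le C\,2^{kp}R^{n-p}y_k .$$
Let $p^*=np/(n-p)$. By \eqref{expo}, $h^{p^*}\ge f^{p^*}u^a$ on $Q_{k+1}$. Sobolev's inequality therefore yields
$$y_{k+1}\le C_\Lambda\,4^{kp^*}\,y_k^{\,n/(n-p)},$$
with $C_\Lambda$ independent of $R$. By the standard lemma on fast geometric convergence, $y_k\to0$ provided $y_0$ is below a threshold independent of $R$. This holds for all large $R$, because \eqref{WH} gives
$$y_0\le C\big(\inf_{B(0,2R)}u\big)^a\to0\qquad(R\to\infty).$$
So $S_\Lambda\cap B(0,R)$ is a null set for all large $R$. That is, $G_1(u)\le\Lambda\,G_2(v)$ a.e.

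The pair $(tu,tv)$ satisfies the same hypotheses for every $t>0$, and $G_i(ts)/t\to s$ as $t\to\infty$. Hence $u\le\Lambda v$ a.e. Letting $\Lambda\to1$, we get $u\le v$ a.e., and therefore everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume $\sigma\ne0$. Otherwise the theorem follows from Theorems \ref{wolff} and \ref{comp}. Apart from the use of Theorem~\ref{comp}, the argument follows \cite{CV,V1,PV}.

We start with (ii). Let $v$ be a positive supersolution and $c_2=\inf v$. By Theorem~\ref{wolff}, $v-c_2\ge K^{-1}\W(v^q\sigma+\mu)>0$. So a constant multiple of $v-c_2$ satisfies the hypothesis of Theorem~\ref{int}(a). Since also $v\ge c_2$, we obtain
\begin{equation}\label{low}
v-c_2\ge C^{-1}\Phi_{c_2}.
\end{equation}
It follows that \eqref{crit} holds and that $\sigma$ is diffuse. In particular, if $\mu$ is diffuse, then so is the Riesz measure of every subsolution.

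Let $u$ be a subsolution with $c_1=\inf u\le c_2$, and let $\nu=\omega[u]$. Then $u\le c_1+K\W\nu$. By Theorem~\ref{int}(c),
$$\W\nu\le C\big(c_1^\theta\,\W\sigma+(\W\nu)^\theta\,\Psi^{1-\theta}+\W\mu\big).$$
Since $\W\nu<\infty$ a.e., Young's inequality gives $u-c_1\le C\Phi_{c_1}$ a.e. By \eqref{low}, there is $t\ge1$ such that
\begin{equation}\label{t}
u-c_1\le t\,(v-c_2)
\end{equation}
a.e., and hence everywhere. Now \eqref{t} implies $u\le tv$, so
$$\omega[u-c_1]\le t^q\,\omega[v]=\omega[t^\theta(v-c_2)].$$
By Theorem~\ref{comp}, \eqref{t} holds with $t^\theta$ in place of $t$. Iterating, we reach $t=1$ in the limit. This proves (ii), and also the uniqueness and the lower bound in (i).

It remains to construct $u_c$. Let $z$ be as in Theorem~\ref{int}(b); by part (a), $\sigma$ is diffuse. We have $\Phi_c\le C\,\W(z^q\sigma+c^q\sigma+\mu)$. By Lemma~\ref{avg}, $\Phi_c<\infty$ a.e.\ and $\inf\Phi_c=0$. Young's inequality shows that $Z=c+\Phi_c$ satisfies $Z\le C(c+z+\W\mu)$. Hence, by Theorem~\ref{int}(b) and (c),
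\begin{equation}\label{Z}
\W(Z^q\sigma+\mu)\le C\,\Phi_c .
\end{equation}

Let $v_0=\ep z$. Using Theorem~\ref{wolff}, choose $v_{j+1}$ entire and superharmonic with
$$\omega[v_{j+1}]=v_j^q\sigma+\mu,\qquad\inf v_{j+1}=c .$$
If $v_j\le tZ$ with $t\ge1$, then \eqref{Z} shows that $v_{j+1}$ exists and that $v_{j+1}\le c+Ct^\theta\Phi_c$. For a large fixed $t$, this is again at most $tZ$. For small $\ep$ we have $v_0\le tZ$ and $v_1\ge K^{-1}\ep^\theta z\ge v_0$. By Theorem~\ref{comp}, the sequence $v_j$ increases. Its limit $u_c$ is positive and satisfies $c\le u_c\le c+C\Phi_c$, so $\inf u_c=c$. By weak convergence of the Riesz measures, $u_c$ solves \eqref{eqA}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bdd}]
All measures are extended by zero outside $\Omega$. We first show that a renormalized solution $u$ with datum $\mu$ satisfies
\begin{equation}\label{maj}
|u|\le C\,\W|\mu|\quad\text{a.e.\ in }\Omega .
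\end{equation}
With $\lambda_k^\pm$ as in \eqref{ren}, the measure $\nu_k=|\mu_0|+\lambda_k^++\lambda_k^-$ is diffuse. Let $z_k$ be entire and superharmonic with $\omega[z_k]=\nu_k$ and $\inf z_k=0$. The function $\phi=\min(1,(T_k(u)-z_k)_+)$ lies in $W_0^{1,p}(\Omega)$ and vanishes on $\{z_k>k\}$. Using it in \eqref{ren} for $u$, and in \eqref{test} for $z_k$, gives
$$\int_\Omega\big(\A(\nabla T_k(u))-\A(\nabla z_k)\big)\cdot\nabla\phi\,dx\le0 .$$
Hence $\phi=0$. The same argument applies to $-u$, so $|T_k(u)|\le K\W\nu_k$.

Now apply Lemma~\ref{avg} to $\nu_k$ and let $k\to\infty$. The measures $\nu_k$ converge narrowly to $|\mu|$. Therefore $\fint_{B(x,r)}|u|^s\,dy\le C(\W|\mu|(x))^s$ whenever $B(x,r)\subset\Omega$. Lebesgue's differentiation theorem gives \eqref{maj}.

Let $w$ be entire and superharmonic, with $\inf w=1$ and Riesz measure $\omega=|\mu_1|+|\mu_2|$. By \eqref{maj} and Theorem~\ref{wolff}, $|u_i|\le Lw$ for some $L$. Put $f=\min(1,(u_1-u_2)_+)$. The function $\eta_Nf\in W_0^{1,p}(\Omega)$ is admissible in \eqref{test} for both $u_1$ and $u_2$. Writing $X=\A(\nabla u_1)-\A(\nabla u_2)$, we obtain
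\begin{equation}\label{last}
\int_{\{0<u_1-u_2<1\}}\eta_N\,X\cdot(\nabla u_1-\nabla u_2)\,dx\le\frac1N\int_{\Omega\cap E_N}[X\cdot\nabla w]_+\,dx .
\end{equation}

Let $F=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)\ge\delta\}$. The part of the right-hand side over $F$ tends to zero by Corollary~\ref{kato}. By H\"older's inequality and \eqref{en} on $\Omega$, the remaining part is at most $C\,e_N(\Omega\setminus F)^{1/p}$. Moreover,
$$\limsup_{N\to\infty}e_N(\Omega\setminus F)\le\omega\big(\overline{\Omega\setminus F}\big).$$
This tends to zero with $\delta$, because $\omega$ is a finite measure carried by $\Omega$. So the right-hand side of \eqref{last} tends to zero.

By strict monotonicity, $\nabla u_1=\nabla u_2$ a.e.\ on $\{0<u_1-u_2<1\}$. Thus $\nabla(\eta_Nf)=f\,\nabla\eta_N$. Poincar\'e's inequality and \eqref{en} for $w$ now give
$$\int_\Omega(\eta_Nf)^p\,dx\le C\int_\Omega|\nabla\eta_N|^p\,dx\le CN^{1-p}\to0 .$$
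Hence $f=0$ a.e.
\end{proof}

\section{Example}\label{example}

In this section we prove Theorem~\ref{ex}. For $x\ne0$ write $r=|x|$ and $\hat x=x/r$. Split vectors as $\xi=\xi_r\hat x+\xi'$, with $\xi'\perp\hat x$. Let $\|\cdot\|_x$ be the norm whose unit ball is the Minkowski sum of the Euclidean unit ball and the disk $\{\xi_r=0,\ |\xi'|\le1\}$. This norm is $C^1$ away from the origin, and
$$\tfrac12|\xi|\le\|\xi\|_x\le|\xi|,\qquad\|\xi\|_x=|\xi_r|\ \text{ if }|\xi'|\le|\xi_r| .$$
For a small $\ep>0$, to be chosen below, define
$$\A_0(x,\xi)=\tfrac1p\nabla_\xi\|\xi\|_x^p,\qquad\A=\A_0+\ep\,\psi(r)\,|\xi|^{p-2}\xi,\qquad\psi(r)=\frac r{(1+r)^2}.$$
Since $\A_0$ is monotone and $\psi>0$, the operator $\A$ satisfies \eqref{struct}. It is also invariant under rotations about the origin.

Let $R=1$ or $R=\infty$, and let $\Omega=\{|x|<R\}$. Put
$$g_\pm(r)=\int_r^R\left[s^{1-n}\Big(1\pm\frac s{2(1+s)}\Big)\right]^{\frac1{p-1}}ds,\qquad u_\pm(x)=(1+\delta\hat x_1)\,g_\pm(r).$$
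Then $u_-\le u_+$. Also $|g_\pm'|$ is comparable to $r^{(1-n)/(p-1)}$, and $g_\pm/r+r|g_\pm''|\le C|g_\pm'|$. Fix $\delta>0$ so small that $|(\nabla u_\pm)'|<|(\nabla u_\pm)_r|$. Then $\A_0(x,\nabla u_\pm)=J(\partial_ru_\pm)\,\hat x$. In $\Omega\setminus\{0\}$ we therefore have
\begin{gather*}
-\dv\A_0(x,\nabla u_\pm)=\pm\tfrac12(1+\delta\hat x_1)^{p-1}\psi(r)\,r^{-n},\\
\big|\dv\big(\psi(r)|\nabla u_\pm|^{p-2}\nabla u_\pm\big)\big|\le C\psi(r)\,r^{-n}.
\end{gather*}
For small $\ep$ it follows that $u_+$ is a supersolution, and $u_-$ a subsolution, of $\dv\A(x,\nabla u)=0$ in $\Omega\setminus\{0\}$.

Solve this equation in the annuli $\{1/j<|x|<\min(j,R)\}$ with boundary values $u_-$. By the classical comparison principle, the solutions lie between $u_-$ and $u_+$ and increase with $j$. Their limit $u$ is $\A$-harmonic in $\Omega\setminus\{0\}$ and tends to zero as $|x|\to R$. Moreover,
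\begin{equation}\label{asym}
\lim_{r\to0}r^{\frac{n-p}{p-1}}\,u(r\hat x)=\frac{p-1}{n-p}\,(1+\delta\hat x_1)
\end{equation}
uniformly in $\hat x$.

Set $u(0)=\infty$. Then $u$ is superharmonic in $\Omega$, and its Riesz measure is $b\,\delta_0$. Here $b>0$, since a superharmonic function with zero Riesz measure is locally bounded. If $R=1$, then $T_k(u)\in W_0^{1,p}(\Omega)$ and $u$ has finite energy near $\partial\Omega$. So, by \cite[Theorem 3.15]{KKT} and a partition of unity, $u$ is a renormalized solution.

Thus $b^{-1/(p-1)}u$ solves the equation with datum $\delta_0$, and so do all its rotations. By \eqref{asym}, infinitely many of these are distinct. \qed

\end{document}
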